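# The Anomalous Quantum Variance of Arithmetic Hyperbolic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a chaotic geodesic flow in any dimension, the quantum variance summed over frequencies up to $T$ is expected to have order $T$. This is shown to fail in every dimension $n\ge3$. For Hecke eigenfunctions the sum is $\gg T^{n-4}$ on every closed congruence hyperbolic manifold of classical type with $n\ge6$. There are closed manifolds on which it is $\gg T^{n-2}$ for $n\ge4$, and $\gg T\log T$ for $n=3$. The excess comes from fixed points of Hecke correspondences, and it survives any division of the spectrum into finitely many classes.

## 1. Introduction

Let $X=\Gamma\backslash\mathbb H^n$ be a closed hyperbolic manifold and let $\phi_j$ be an orthonormal basis of $L^2(X)$ with
$$\Delta\phi_j+(\rho^2+t_j^2)\phi_j=0,\qquad \rho=\tfrac{n-1}2 .\tag{1}$$
We take $t_j\ge0$, apart from finitely many imaginary values which are included in all sums over $t_j\le T$. Write $A_0$ for the space of smooth real functions on $X$ of mean zero. For $\psi\in A_0$ put
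$$\omega_j(\psi)=\int_X\psi\,|\phi_j|^2,\qquad S_\psi(T)=\sum_{t_j\le T}\omega_j(\psi)^2 .\tag{2}$$
The sum has $\asymp T^n$ terms. Quantum ergodicity is the statement that it is $o(T^n)$, and Zelditch [Z1] proved that it is $O(T^n/\log T)$.

Its true size was predicted by Feingold and Peres [FP] and by Eckhardt et al. [E]. Let $\mathcal G_t$ be the geodesic flow and $m$ the Liouville probability measure. The classical variance is
$$V(\psi)=\int_{\mathbb R}\int_{S^*X}(\psi\circ\mathcal G_t)\,\psi\,dm\,dt .\tag{3}$$
For a uniformly hyperbolic system with no symmetry besides time reversal, the local mean square of $\omega_j(\psi)$ should be proportional to $V(\psi)$ divided by the density of states (see [Sc, §1]). In every dimension this gives
$$S_\psi(T)\sim \mathrm{const}\cdot V(\psi)\,T .\tag{4}$$

The prediction has been tested rigorously on arithmetic surfaces. There the Hecke operators alter the constant in (4) by special values of $L$-functions, but leave the order of magnitude unchanged. For the modular surface Luo and Sarnak [LS] obtained the bound $O(T^{1+\epsilon})$, and the asymptotics are due to Zhao [Zh] and Sarnak–Zhao [SZ]. Nelson [N] treated compact quaternionic surfaces, with harmonic weights, and he records the order $T$ as the expected one in general [N, §1.1]. In dimension three, the mean Lindelöf bound of Li and Qi [LQ] corresponds to the estimate $O(T^{1+\epsilon})$ for Eisenstein observables on Bianchi manifolds. We show that from dimension three on, the order of magnitude itself can be wrong.

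Let $n\ge3$ and let $F$ be a totally real field. Let $\mathbf G$ be the isometry group of either

* (I) a quadratic space $(E,\langle\,,\rangle)$ of dimension $n+1$ over $F$, or
* (II) a skew-hermitian space of rank $(n+1)/2$ over a quaternion division algebra over $F$.

We assume that $\mathbf G$ is anisotropic over $F$, is $O(n,1)$ at one real place, and is $O(n+1)$ at the others. The elements of $\mathbf G(F)$ preserving each sheet of the hyperboloid form a group $G$ of isometries of $\mathbb H^n$. Let
$$K=K_\Sigma\times\prod_{\mathfrak p\notin\Sigma}K_{\mathfrak p}$$
be a compact open subgroup of $\mathbf G(\mathbb A_f)$. Here $\Sigma$ is a finite set of primes containing those above $2$, and for $\mathfrak p\notin\Sigma$ the group $K_{\mathfrak p}$ is the orthogonal group of a unimodular lattice. If $\Gamma=G\cap K$ is torsion free, we call $X$ a *congruence manifold* of type I or II. For $n\ne3,7$ every closed arithmetic hyperbolic manifold is commensurable with one of these (see [LM]).

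Let $\Lambda$ be the group of elements of $G$ whose $\Sigma$-component lies in $K_\Sigma$. For $g\in G$ and $D=D(g):=G\cap KgK$ put
$$T_D\phi(x)=\sum_{\gamma\in\Gamma\backslash D}\phi(\gamma x),\qquad \deg D=|\Gamma\backslash D| .\tag{5}$$
The sets $D(g)$ with $g\in\Lambda$ form a partition $\mathcal D$ of $\Lambda$, and the corresponding $T_D$ are the unramified Hecke operators. They are self-adjoint and commute with $\Delta$ and with each other. From now on $\phi_j$ is any *Hecke basis*, meaning that $T_D\phi_j=\lambda_j(D)\phi_j$ for all $D\in\mathcal D$.

Although $\Gamma$ acts freely, $\Lambda$ does not. Write $Z_\gamma\subset\mathbb H^n$ for the fixed set of $\gamma$. We will see that $\Lambda$ always contains rotations with $Z_\gamma$ of codimension two. Put
$$c=1\ \text{ if $\Lambda$ contains a reflection},\qquad c=2\ \text{ otherwise.}\tag{6}$$
Fix $\chi\ge0$ in $C_c^\infty(\mathbb H^n)$ with $\sum_{\gamma\in\Gamma}\chi(\gamma x)=1$, and define
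$$\mu_D(\psi)=\sum_{\substack{\gamma\in D\\ \operatorname{codim}Z_\gamma=c}}\Big(2\sin\frac{\theta_\gamma}2\Big)^{-c}\int_{Z_\gamma}\chi\psi ,\tag{7}$$
where $\theta_\gamma\in(0,\pi]$ is the angle of rotation, and $\theta_\gamma=\pi$ for a reflection. This is a nonnegative measure on $X$, independent of $\chi$, carried by finitely many closed immersed totally geodesic submanifolds. Let
$$\mathcal N=\{\psi\in A_0:\ \mu_D(\psi)=0\text{ for all }D\in\mathcal D\},\qquad \alpha_d=(2\pi)^{-d}\operatorname{vol}(S^{d-1}).$$

**Theorem 1.** *Let $X$ be a congruence manifold with $n>2c$. For every Hecke basis and every $\psi\in A_0$,*
$$\liminf_{T\to\infty}\frac{S_\psi(T)}{T^{n-2c}}\ \ge\ Q(\psi):=\frac{\alpha_{n-c}^2}{(n-2c)\,\alpha_n\operatorname{vol}(X)}\sum_{D\in\mathcal D}\frac{\mu_D(\psi)^2}{\deg D}.\tag{8}$$
*The null space $\mathcal N$ of $Q$ is closed and has infinite codimension in $A_0$.*

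The value $Q(\psi)=\infty$ is allowed. The exponent $n-2c$ exceeds $1$ for every congruence manifold with $n\ge6$, and for $n\ge4$ when $c=1$. If $n=3$ and $c=1$, each Hecke operator contributes at exactly the order $T$. In this case we prove, for $F=\mathbb Q$, that the series in (8) diverges, and more precisely:

**Theorem 2.** *Suppose that $n=3$, $F=\mathbb Q$ and $c=1$. For every Hecke basis and every $\psi\in A_0\setminus\mathcal N$, as $T\to\infty$,*
$$S_\psi(T)\gg_\psi T\log T .\tag{9}$$

**Theorem 3.** *Every group of type I has a subgroup $K$ for which $\Gamma$ is torsion free and $c=1$. Moreover, every congruence manifold of type I, whatever $K$ is, has some Hecke basis for which $S_\psi(T)\gg T^{n-2}$ for some $\psi\in A_0$.*

Apply this to the form $x_1^2+x_2^2+x_3^2-7x_0^2$ over $\mathbb Q$, and for $n\ge4$ to $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\mathbb Q(\sqrt2)$. We obtain our main conclusion.

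**Corollary 1.** *For each $n\ge3$ there is a closed hyperbolic $n$-manifold on which $S_\psi(T)/T\to\infty$ for every Hecke basis and an open dense set of $\psi\in A_0$. For $n\ge6$ every congruence manifold has this property.*

There are cheap ways to inflate (2). If $X$ itself has a reflection, the even and the odd eigenfunctions have mean values of size $1/t_j$ and of opposite signs. Such an effect disappears when the spectrum is separated into symmetry classes and each class is centered at its own mean. The effect found here does not.

**Corollary 2.** *In the setting of Theorem 1, let $\psi_0,\dots,\psi_\ell\in A_0$ be linearly independent modulo $\mathcal N$. Then for large $T$, uniformly over all real sequences $e^{(1)},\dots,e^{(\ell)}$,*
$$\sum_{i=0}^{\ell}\ \min_{a\in\mathbb R^\ell}\ \sum_{t_j\le T}\Big(\omega_j(\psi_i)-\sum_{\nu=1}^\ell a_\nu e^{(\nu)}_j\Big)^2\gg T^{n-2c}.\tag{10}$$
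*In the setting of Theorem 2 the right side can be replaced by $T\log T$.*

For example, the $e^{(\nu)}$ may be the indicator functions of finitely many classes, multiplied by finitely many powers of $1/t_j$.

The individual bound suggested by (4) is $\omega_j(\psi)\ll t_j^{-(n-1)/2+\epsilon}$. It fails as soon as $n>2c+1$:

**Corollary 3.** *If $\psi\in A_0\setminus\mathcal N$, there is $\delta>0$ such that, for large $T$, at least $\delta T^{n-c}$ of the $t_j\in[T/2,T]$ satisfy $|\omega_j(\psi)|\ge\delta T^{-c}$.*

**Remark 1.** For $n=5$ and $c=2$ the bound (8) has order $T$, but it still contradicts (4). Indeed the spectral gap gives $V(\psi)\ll\|\psi\|_2^2$, while $Q(\psi)/\|\psi\|_2^2$ is unbounded because the $\mu_D$ are singular.

**Remark 2.** We prove no matching upper bounds, and we make no claim about non-arithmetic manifolds. For $c=2$ and $n=3,4$, we do not decide whether some Hecke basis has variance of order $T$.

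**Remark 3.** The closest phenomenon known to us is due to Kelmer [K], who found unusually large matrix elements for quantized toral automorphisms with invariant rational subspaces. Lower bounds for the rate of quantum ergodicity on manifolds go back to Zelditch [Z2].

The proofs are arranged as follows. Section 2 contains the facts about $\Lambda$ that we need. In Section 3 we compute the mean of $\lambda_j(D)\omega_j(\psi)$. The identity contributes nothing, since $\psi$ has mean zero, so the largest fixed sets give the main term. The local calculation is of the kind made by Donnelly [D] for isometries. Fixed points of Hecke correspondences were used by Milićević [M] to produce large values of eigenfunctions. In Section 4 we correlate $\omega_j(\psi)$ with a short combination of Hecke eigenvalues, as in the method of Rudnick and Soundararajan [RS] for moments of $L$-functions. This gives Theorem 1 and Corollaries 2 and 3. In Section 5 we realize the $\mu_D(\psi)$ as Fourier coefficients of a theta series and prove Theorem 2. For closed geodesics on the modular surface, such realizations are used in [KS] and [LRS]. Theorem 3 is proved in Section 6.

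## 2. Hecke Correspondences

We use weak and strong approximation for the spin cover of $\mathbf G$ [PR, Ch. 7]. We also use the Cartan decomposition [Sat]: for $\mathfrak p\notin\Sigma$, a double coset of $K_{\mathfrak p}$ is determined by its elementary divisors, and these occur in reciprocal pairs. Each such double coset is therefore its own inverse, and the local Hecke algebra is commutative.

**Proposition 1.** *For $g\in G$ the map $\Gamma\backslash D(g)\to K\backslash KgK$ is a bijection. If $D\in\mathcal D$, then $D^{-1}=D$, and $T_D$ is self-adjoint and commutes with $T_{D(g)}$ for every $g\in G$.*

*Proof.* Injectivity is clear. The image of $\mathrm{Spin}(\mathbb A_f)$ in $\mathbf G(\mathbb A_f)$ contains all commutators. The image of $\mathrm{Spin}(F)$ lies in $G$, since the real spin group is connected. By strong approximation, every commutator therefore lies in $KG$. For $k\in K$ we get
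$$gk=k\,(k^{-1}gkg^{-1})\,g\in KG,$$
which is surjectivity. It follows that composition of the $T_{D(g)}$ corresponds to convolution of the functions $1_{KgK}$. For $g\in\Lambda$ this function is central and invariant under inversion, by the Cartan decomposition. The adjoint of $T_D$ is $T_{D^{-1}}$. ∎

**Proposition 2.** *The group $\Lambda$ contains a rotation whose fixed set has codimension two. The space $\mathcal N$ is closed and of infinite codimension in $A_0$.*

*Proof.* Diagonalize the form over $F$. In type I, two of the basis vectors span a plane that is positive definite at the noncompact place. In type II, each basis line corresponds at that place to a real quadratic plane. These planes add up to a space of signature $(n,1)$, so one of them is positive definite. In both cases $\mathbf G$ contains a one-dimensional $F$-torus which acts on $\mathbb R^{n,1}$ by rotating a positive definite plane and fixing its complement. This torus is a rational curve, so it has $F$-points different from $1$ that are arbitrarily close to $1$ at the primes of $\Sigma$. Such points lie in $\Lambda$.

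By weak approximation, the closure of $\Lambda$ contains $SO^0(n,1)$. The union of the $Z_\gamma$ of codimension $c$, for $\gamma\in\Lambda$, is nonempty and $\Lambda$-invariant, hence dense. So the supports of the $\mu_D$ have dense union in $X$, while each of them is a closed null set.

Suppose that $\mathcal N$ had finite codimension. Then there would be $D_1,\dots,D_r$ such that every $\mu_D$ is a linear combination of the $\mu_{D_i}$ and the volume measure. The coefficient of the volume measure must vanish, as the other measures are singular. All the supports would then lie in one closed null set, a contradiction. That $\mathcal N$ is closed is clear. ∎

## 3. Twisted Mean Values

Let $h\in C_c^\infty((0,1))$ be nonnegative and not identically zero. Extend it to an even function, interpret $h(t_j/T)$ as $0$ for imaginary $t_j$, and put
$$I_d(h)=(2\pi)^{-d}\int_{\mathbb R^d}h(|\xi|)\,d\xi=\alpha_d\int_0^1h(s)s^{d-1}ds .$$

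**Proposition 3.** *For fixed $D,D'\in\mathcal D$ and $\psi\in A_0$, as $T\to\infty$,*
$$\sum_jh\Big(\frac{t_j}T\Big)\lambda_j(D)\,\omega_j(\psi)=T^{n-c}\big(I_{n-c}(h)\,\mu_D(\psi)+o(1)\big),\tag{11}$$
$$\sum_jh\Big(\frac{t_j}T\Big)\lambda_j(D)\lambda_j(D')=T^{n}\big(I_n(h)\operatorname{vol}(X)\,\delta_{D,D'}\deg D+o(1)\big).\tag{12}$$

Formula (12) is a standard orthogonality relation (compare [RW]). We prove both formulas, since Section 5 needs the dependence on $D$.

*Proof.* We begin with the kernel. Write $h(s)=\int_{\mathbb R}\hat h(\tau)\cos(s\tau)\,d\tau$. Fix an even $\beta\in C_c^\infty((-1,1))$ equal to $1$ near $0$, and for $R\ge1$ put
$$h_R(s)=\int_{\mathbb R}\hat h(\tau)\beta(\tau/R)\cos(s\tau)\,d\tau .$$
Since $\hat h$ is a Schwartz function,
$$h_R(s)-h(s)\ll_AR^{-A}(1+|s|)^{-A}\qquad(s\in\mathbb R).\tag{13}$$
Let $k_T$ be the radial function with spherical transform $h_T(t/T)$. By the inversion formula [H, Ch. IV],
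$$k_T(r)=\int_0^\infty h_T(t/T)\,\varphi_t(r)\,\mathrm{pl}(t)\,dt .\tag{14}$$
Here $\mathrm{pl}(t)\sim\alpha_nt^{n-1}$ is the Plancherel density, and $\varphi_t(r)$ is the mean of $(\cosh r+\xi_1\sinh r)^{-\rho+it}$ over $\xi\in S^{n-1}$. For real $t$ we have $|\varphi_t|\le1$.

By the Paley–Wiener theorem, the kernel with transform $h_R(t/T)$ vanishes for $r\ge R/T$. Thus $k_T$ is supported in $[0,1]$. For $1/T\le r\le1$ we may also subtract $h_{Tr}(t/T)$ from $h_T(t/T)$ in (14) without changing $k_T(r)$. Then (13) gives, for all $r\ge0$,
$$k_T(r)\ll_AT^n(1+Tr)^{-A}.\tag{15}$$
Substituting $t=Ts$ in (14), we also find that, locally uniformly in $u$,
$$T^{-n}k_T(u/T)\longrightarrow k_\infty(u):=(2\pi)^{-n}\int_{\mathbb R^n}h(|\xi|)e^{iu\xi_1}d\xi .\tag{16}$$

Applying $T_D$ to the pre-trace formula gives
$$\sum_jh_T(t_j/T)\lambda_j(D)|\phi_j(x)|^2=\sum_{\gamma\in D}k_T(d(\gamma x,x)).$$
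We have $|\lambda_j(D)|\le\deg D$, and $h_T(t_j/T)=O(1)$ for imaginary $t_j$. By (13) and Weyl's law, for any $f\in C^\infty(X)$,
$$\sum_jh\Big(\frac{t_j}T\Big)\lambda_j(D)\int_Xf|\phi_j|^2=\sum_{\gamma\in D}J_\gamma(f)+O(\deg D),\qquad J_\gamma(f)=\int_{\mathbb H^n}\chi f\,k_T(d(\gamma x,x))\,dx.\tag{17}$$
Only $\gamma$ in a fixed compact set of isometries contribute. Each coset $\Gamma\gamma$ meets that set in $O(1)$ points, so there are $O(\deg D)$ nonzero terms. We distinguish four cases.

(a) *The identity.* Here $J_1(f)=k_T(0)\int_Xf$, and $k_T(0)\sim I_n(h)T^n$.

(b) *Elements with $\operatorname{rank}(\gamma-1)\ge l$ on $\mathbb R^{n,1}$.* We claim that, uniformly in $\gamma$,
$$J_\gamma(f)\ll T^{n-l}\,\|\wedge^l(\gamma-1)\|^{-1},\tag{18}$$
where norms refer to a fixed Euclidean structure. If $x\in\operatorname{supp}\chi$ and $d(\gamma x,x)\le r\le2$, then $|(\gamma-1)x|\ll r$. The volume of a subset of the hyperboloid is proportional to the Lebesgue measure of the cone joining it to $0$. For the set of these $x$, the cone lies in
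$$\{x\in\mathbb R^{n+1}:\ |x|\ll1,\ |(\gamma-1)x|\ll r\}.$$
This has measure $\ll r^l/(\sigma_1\cdots\sigma_l)$, where $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values of $\gamma-1$. The product $\sigma_1\cdots\sigma_l$ is $\|\wedge^l(\gamma-1)\|$. Summing over $r=2^i/T$ and using (15) proves (18).

(c) *A fixed $\gamma$ without fixed points.* Then $d(\gamma x,x)$ is bounded below on $\operatorname{supp}\chi$, and $J_\gamma(f)\ll T^{-A}$.

(d) *A fixed $\gamma$ with $Z_\gamma$ of codimension $c$.* Write $x=\exp_z\nu$ with $z\in Z_\gamma$ and $\nu\in\mathbb R^c$ normal to $Z_\gamma$. Then
$$\sinh\tfrac12d(\gamma x,x)=\sin\tfrac{\theta_\gamma}2\,\sinh|\nu|,\qquad dx=(1+O(|\nu|^2))\,d\nu\,dz .$$
Replace $\nu$ by $\nu/T$. By (15), (16) and dominated convergence,
$$T^{c-n}J_\gamma(f)\longrightarrow\int_{\mathbb R^c}k_\infty\big(2\sin\tfrac{\theta_\gamma}2\,|\nu|\big)d\nu\int_{Z_\gamma}\chi f=\frac{I_{n-c}(h)}{(2\sin\frac{\theta_\gamma}2)^c}\int_{Z_\gamma}\chi f .\tag{19}$$
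The last equality is Fourier inversion in $c$ of the variables.

Now take $f=\psi$. The identity contributes $0$. If $\gamma\ne1$ in $\Lambda$ has a fixed point, then $\operatorname{rank}(\gamma-1)=\operatorname{codim}Z_\gamma\ge c$. So (b), (c) and (d) give (11).

For (12), write $T_DT_{D'}\phi(x)=\sum_{\gamma\in\Gamma\backslash D'D}m(\gamma)\phi(\gamma x)$. The multiplicities satisfy
$$m\ge0,\qquad \sum_{\gamma\in\Gamma\backslash D'D} m(\gamma)=\deg D\deg D',\qquad m(1)=\delta_{D,D'}\deg D,$$
the last because $D^{-1}=D$. The argument for (17), with $f=1$, gives
$$\sum_jh\Big(\frac{t_j}T\Big)\lambda_j(D)\lambda_j(D')=\sum_{\gamma\in D'D}m(\gamma)J_\gamma(1)+O(\deg D\deg D').\tag{20}$$
Now (12) follows from (a) and from (18) with $l=1$. ∎

## 4. The Lower Bound by $Q$

For a finite set $\mathcal E\subset\mathcal D$ put
$$B_{\mathcal E}(\psi)=\sum_{D\in\mathcal E}\frac{\mu_D(\psi)^2}{\deg D},\qquad R_j=\sum_{D\in\mathcal E}\frac{\mu_D(\psi)}{\deg D}\lambda_j(D).$$
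By Cauchy's inequality,
$$\Big(\sum_jh(t_j/T)R_j\,\omega_j(\psi)\Big)^2\le S_\psi(T)\sum_jh(t_j/T)^2R_j^2 .\tag{21}$$

*Proof of Theorem 1.* We may assume $B_{\mathcal E}(\psi)>0$. Evaluate the left side of (21) by (11), and the right side by (12) with $h^2$ in place of $h$. This gives
$$\liminf_{T\to\infty}\frac{S_\psi(T)}{T^{n-2c}}\ge\frac{I_{n-c}(h)^2}{I_n(h^2)\operatorname{vol}(X)}\,B_{\mathcal E}(\psi).\tag{22}$$
Since $n>2c$, we can let $h$ tend to $s^{-c}$ in $L^2((0,1),s^{n-1}ds)$. Then $I_{n-c}(h)^2/I_n(h^2)$ tends to $\alpha_{n-c}^2/((n-2c)\alpha_n)$. Letting $\mathcal E$ exhaust $\mathcal D$ proves (8). The assertion about $\mathcal N$ is in Proposition 2. ∎

The bound is uniform in the following sense. Let $W\subset A_0$ be finite dimensional with $W\cap\mathcal N=0$. Some $B_{\mathcal E}$ is positive definite on $W$, and by linearity (11) holds uniformly on the unit sphere of $W$. Hence $S_\psi(T)\gg T^{n-2c}$ uniformly on that sphere. In Section 5 we prove (9) with the same uniformity.

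*Proof of Corollary 2.* Regard $\omega(\psi)=(\omega_j(\psi))_{t_j\le T}$ and the $e^{(\nu)}$ as vectors in a Euclidean space. Let $\Pi$ be the orthogonal projection onto the complement of the $e^{(\nu)}$. There is a unit vector $u\in\mathbb R^{\ell+1}$ such that, for $\psi=\sum u_i\psi_i$, the vector $\omega(\psi)$ is orthogonal to all $\ell$ of the $e^{(\nu)}$. Then
$$S_\psi(T)=\Big\|\sum_iu_i\,\Pi\omega(\psi_i)\Big\|^2\le\sum_i\|\Pi\omega(\psi_i)\|^2 .$$
The last sum is the left side of (10). Apply the uniform lower bound on the span of the $\psi_i$. ∎

*Proof of Corollary 3.* Choose $D$ with $\mu_D(\psi)\ne0$, and $h$ supported in $(\frac12,1)$. Since $|\lambda_j(D)|\le\deg D$, formula (11) gives
$$\sum_{T/2\le t_j\le T}|\omega_j(\psi)|\gg T^{n-c}.\tag{23}$$
By Weyl's law the terms smaller than $\delta T^{-c}$ contribute $O(\delta T^{n-c})$. Each remaining term is at most $\|\psi\|_\infty$. Taking $\delta$ small gives the result. ∎

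## 5. Theta Series

In this section $n=3$, $F=\mathbb Q$ and $c=1$. The group is of type I, since in type II the rank of $\gamma-1$ is always even. Fix a finite dimensional $W\subset A_0$ with $W\cap\mathcal N=0$. All estimates will be uniform for $\psi$ in its unit sphere.

Choose a $K$-stable integral lattice $L\subset E$ such that $L_p$ is unimodular and $K_p=O(L_p)$ for $p\notin\Sigma$. For $q\ge1$ prime to $\Sigma$, let $D_q$ be the set of $\gamma\in\Lambda$ with elementary divisors $(q,1,1,q^{-1})$ at all $p\notin\Sigma$. It is either empty or a member of $\mathcal D$. Put
$$P(q)=\mu_{D_q}(\psi),\qquad b(q)=\sum_{d^2\mid q}P(q/d^2),$$
with $P(q)=0$ if $D_q$ is empty. Throughout, $q$ runs over positive integers prime to $\Sigma$, and empty $D_q$ are omitted from sums involving $\deg D_q$.

We first show that
$$\deg D_q\le q^2\prod_{p\mid q}(1+p^{-1})^2 .\tag{24}$$
By Proposition 1 the degree is a product of local degrees. If $p^e\,\|\,q$, the local degree counts lattices of the form
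$$p^{-e}\mathbb Z_pu+\{x\in L_p:\langle x,u\rangle\equiv0\bmod p^e\},$$
with $u\in L_p$ primitive and isotropic. If $u+p^ez$ is also isotropic, then $\langle u,z\rangle\equiv0\bmod p^e$. So the lattice depends only on the point defined by $u$ on the projective quadric modulo $p^e$. A smooth quadric surface has at most $p^{2e-2}(p+1)^2$ such points, and (24) follows.

Next we list the reflections in $\Lambda$. They are the maps
$$r_vx=x-2\frac{\langle x,v\rangle}{\langle v,v\rangle}v$$
with $v\in L$ primitive, $\langle v,v\rangle>0$ and $r_v\in K_\Sigma$. Write $\langle v,v\rangle=sq$, where $s$ is composed of primes in $\Sigma$ and $q$ is prime to $\Sigma$. For $p\notin\Sigma$ we have $r_vL_p+L_p=L_p+q^{-1}\mathbb Z_pv$, so $r_v\in D_q$. Consequently, for $\psi\ne0$ in $W$, some $P(q)$ is nonzero, and hence some $b(q)$ is nonzero.

Let $L(s)$ be the set of $v\in L$ that are primitive at each prime of $\Sigma$, have $r_v\in K_\Sigma$, and have $s$ as the $\Sigma$-part of $|\langle v,v\rangle|$. These are open and closed conditions at $\Sigma$, so $L(s)$ is a finite union of cosets of a sublattice. It is stable under $\Gamma$. It is empty unless $s\mid2\det L$, because $r_v$ preserves $L_p$ for $p\in\Sigma$.

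Write $Z_v=Z_{r_v}$, and let $\Gamma_v$ be the stabilizer of $v$. Each reflection arises from two primitive vectors, and has weight $\frac12$ in (7). Unfolding $\chi$ therefore gives
$$b(q)=\frac14\sum_s\ \sum_{\substack{v\in\Gamma\backslash L(s)\\ \langle v,v\rangle=sq}}\ \int_{\Gamma_v\backslash Z_v}\psi .\tag{25}$$

Put $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$ and $e(x)=e^{2\pi ix}$. Fix a nonzero $w\in C_c^\infty((1,2))$ with $0\le w\le1$.

**Proposition 4.** *There are $N\ge1$ and a smooth cuspidal function $\Theta$ on $\Gamma_1(N)\backslash SL_2(\mathbb R)$, depending linearly on $\psi\in W$, such that $\Theta$ and all its right derivatives decay rapidly and*
$$\Theta(n(x)a(y))=y\sum_qb(q)\,w(qy)\,e(qx).\tag{26}$$

*Proof.* It suffices to treat the members of a basis of $W$. Let $G_\infty=\operatorname{Isom}(\mathbb H^3)$. Fix $v_0\in E_{\mathbb R}$ with $\langle v_0,v_0\rangle=1$, let $H\subset G_\infty$ be its stabilizer, and fix $o\in Z_{v_0}$. Lift $\psi$ to $\Gamma\backslash G_\infty$ by $\psi(g)=\psi(go)$.

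By the theorem of Dixmier and Malliavin [DM], a smooth vector in a unitary representation is a finite sum of convolutions of smooth vectors with test functions. We apply it in the space of functions of mean zero, and obtain
$$\psi(g)=\sum_i\int_{G_\infty}f_i(u)\psi_i(gu)\,du,\tag{27}$$
with $f_i\in C_c^\infty(G_\infty)$ and $\psi_i$ smooth of mean zero. Define $\Phi_{s,i}\in C_c^\infty(E_{\mathbb R})$, supported on vectors of positive norm, by
$$\Phi_{s,i}\big(\sqrt{s\xi}\;u^{-1}v_0\big)=w(\xi)\int_Hf_i(\eta u)\,d\eta\qquad(\xi>0,\ u\in G_\infty).$$

Let $\pi_s$ be the Weil representation of $SL_2(\mathbb R)$ attached to the quaternary form $\langle v,v\rangle/s$, so that
$$\pi_s(n(x)a(y))\Phi(v)=y\,e\big(x\langle v,v\rangle/s\big)\,\Phi(\sqrt y\,v).$$
For a Schwartz function $\Phi$ put
$$\vartheta_s(\tau,g;\Phi)=\sum_{v\in L(s)}(\pi_s(\tau)\Phi)(g^{-1}v).$$
We use the transformation law of theta series [W]. It says that $\vartheta_s$ is left invariant in $\tau$ under a principal congruence subgroup. It also says that, for $\sigma\in SL_2(\mathbb Z)$, the function $\vartheta_s(\sigma\tau,g;\Phi)$ is a sum of the same shape, with the indicator of $L(s)$ replaced by a periodic function on a lattice in $E$. Define
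$$\Theta(\tau)=\frac14\sum_{s,i}\int_{\Gamma\backslash G_\infty}\vartheta_s(\tau,g;\Phi_{s,i})\,\psi_i(g)\,dg .$$
Since $\langle v,v\rangle/s$ is an integer on $L(s)$, this is also invariant under $n(1)$, and hence under some $\Gamma_1(N)$.

In the expansion of $\Theta(\sigma\tau)$ the term $v=0$ vanishes, because $\psi_i$ has mean zero. Every other term has nonzero frequency $\langle v,v\rangle/s$, because $E$ is anisotropic. So $\Theta$ is cuspidal. For $\tau\in n(x)a(y)SO(2)$ with $y\ge1$, and $g$ in a compact set, the terms $v\ne0$ sum to $O(y^{-A})$. This gives rapid decay. Right derivatives only change the Schwartz function.

It remains to prove (26). Consider the $\Gamma$-orbit of $v=\sqrt{sq}\,g_vv_0$, with $g_v\in G_\infty$, and put $\Gamma'=g_v^{-1}\Gamma_vg_v\subset H$. After unfolding, its contribution to $\Theta(n(x)a(y))$ is $\frac14y\,w(qy)e(qx)$ times
$$\sum_i\int_{\Gamma'\backslash G_\infty}\psi_i(g_vu)\int_Hf_i(\eta u)\,d\eta\,du=\int_{\Gamma'\backslash H}\sum_i\int_{G_\infty}f_i(u)\psi_i(g_v\eta u)\,du\,d\eta=\int_{\Gamma'\backslash H}\psi(g_v\eta)\,d\eta .$$
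The last step is (27). As $H$ is the isometry group of $Z_{v_0}$, we can normalize its Haar measure so that this equals $\int_{\Gamma_v\backslash Z_v}\psi$ for all $v$. Now (26) follows from (25). ∎

**Proposition 5.** *As $Y\to\infty$,*
$$B(Y):=\sum_{q\le Y}\frac{P(q)^2}{\deg D_q}\gg\log Y .\tag{28}$$

*Proof.* By (26) the map $\psi\mapsto\Theta$ is injective on $W$, so $\|\Theta\|_2\gg1$. The closed horocycles $\{n(x)a(y):0\le x\le1\}$ equidistribute in $\Gamma_1(N)\backslash SL_2(\mathbb R)$ as $y\to0$ ([Sa], [EM]). With the probability measure on this space, Parseval's identity gives
$$y^2\sum_qb(q)^2w(qy)^2\longrightarrow\|\Theta\|_2^2 .\tag{29}$$

Because of the Euler product in (24), we must check that this mass is not carried by integers with many small prime factors. For $p\nmid N$ the classical Hecke operator is
$$\mathsf T_p\Psi(\tau)=\sum_{l\bmod p}\Psi\big(n(l/p)a(1/p)\tau\big)+\Psi(\sigma_pa(p)\tau),$$
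with a suitable $\sigma_p\in SL_2(\mathbb Z)$. It commutes with right derivatives. On the cuspidal subspace of $L^2$ its norm is at most $2p^{3/4}$, by [GJ, Theorem 9.3].

A smooth cuspidal $\Psi$ is bounded pointwise by a constant times the sum of the $L^2$ norms of its right derivatives of order at most three. Indeed, the local Sobolev inequality uses two derivatives and loses a factor $y^{1/2}$ at height $y$ in a cusp. The vanishing of the constant term gains a factor $y^{-1}$ at the cost of one more derivative.

Hence $\|\mathsf T_p\Theta\|_\infty\ll p^{3/4}$. Evaluating at $n(px)a(py)$, we get
$$\frac1p\sum_{l\bmod p}\Theta\big(n(x+l/p)a(y)\big)\ll p^{-1/4}$$
for all $x$ and $y$. The left side consists of the terms of (26) with $p\mid q$. By Parseval's identity again,
$$y^2\sum_{q\equiv0\,(p)}b(q)^2w(qy)^2\ll p^{-1/2}.\tag{30}$$
For the finitely many $p\mid N$ this holds because $\Theta$ is bounded.

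Call $q$ *ordinary* if $\sum_{p\mid q}p^{-1}\le C$. By (30), the other $q$ contribute $O(C^{-1}\sum_pp^{-3/2})$ to the left side of (29). Fix $C$ so large that this is at most $\frac12\|\Theta\|_2^2$. For small $y$ it follows that
$$\sum_{\substack{1/y<q<2/y\\ q\text{ ordinary}}}\frac{b(q)^2}{q^2}\gg1 .$$
Summing dyadically, the sum over ordinary $q\le Y$ is $\gg\log Y$.

Divisors of ordinary integers are ordinary, and
$$\frac{b(q)}q=\sum_{d^2\mid q}\frac1{d^2}\,\frac{P(q/d^2)}{q/d^2}.$$
Minkowski's inequality therefore gives
$$\log Y\ll\sum_{\substack{q\le Y\\ \text{ordinary}}}\frac{b(q)^2}{q^2}\le\zeta(2)^2\sum_{\substack{q\le Y\\ \text{ordinary}}}\frac{P(q)^2}{q^2}.$$
For ordinary $q$, (24) gives $\deg D_q\le e^{2C}q^2$. This proves (28). ∎

*Proof of Theorem 2.* We make Proposition 3 uniform for $q,q'\le Y$. By (24) we have $\deg D_q\ll Y^3$.

If $\gamma\in D_q$, then $q\gamma$ maps $L$ into $L$. So $\|\wedge^l(\gamma-1)\|\gg Y^{-l}$ whenever $\operatorname{rank}(\gamma-1)\ge l$. An element of $G$ with $\operatorname{rank}(\gamma-1)=1$ is a reflection. By (18) with $l=2$, every $\gamma\in D_q$ other than the identity and the reflections has $J_\gamma(\psi)\ll TY^2$.

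For a reflection, the coordinates of case (d) give $d(\gamma x,x)=2|\nu|$. By (15) we have $\int_{\mathbb R}|\nu|\,|k_T(2|\nu|)|\,d\nu\ll T$. Hence, uniformly in $\gamma$,
$$J_\gamma(\psi)=\frac{\kappa_T}2\int_{Z_\gamma}\chi\psi+O(T),\qquad \kappa_T=\int_{\mathbb R}k_T(|u|)\,du\sim I_2(h)T^2 .$$
There are $O(\deg D_q)$ nonzero terms in (17), so
$$\sum_jh(t_j/T)\lambda_j(D_q)\,\omega_j(\psi)=\kappa_TP(q)+O(TY^5).\tag{31}$$

If $\gamma\ne1$ lies in $D_{q'}D_q$, then $\|\gamma-1\|\gg Y^{-2}$. So (20) for the weight $h^2$, together with (18) for $l=1$, gives
$$\sum_jh(t_j/T)^2\lambda_j(D_q)\lambda_j(D_{q'})=\kappa_T'\,\delta_{q,q'}\deg D_q+O(T^2Y^8),\qquad\kappa'_T\asymp T^3 .\tag{32}$$

In (21) take $\mathcal E$ to be the set of nonempty $D_q$ with $q\le Y$. The sum (7) has $O(\deg D_q)$ bounded terms, so the coefficients $P(q)/\deg D_q$ are $O(1)$. From (31) and (32) we get
$$\big(\kappa_TB(Y)+O(TY^6)\big)^2\le S_\psi(T)\,\big(\kappa'_TB(Y)+O(T^2Y^{10})\big).$$
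Choose $Y=T^{1/11}$. By Proposition 5 both error terms are negligible, and $S_\psi(T)\gg TB(Y)\gg T\log T$. ∎

## 6. Removing the Torsion

Let $\mathbf G$ be of type I. To prove Theorem 3 we have to eliminate the torsion in $\Gamma$ while keeping a reflection in each local group. Principal congruence subgroups do not allow this, and we use spinor norms instead.

Let $L\subset E$ be a lattice over the integers of $F$, and put $\Gamma_0=G\cap O(L)$. Let $\mathrm{sn}$ be the spinor norm, normalized by $\mathrm{sn}(r_v)=\langle v,v\rangle$ modulo squares. Since $\Gamma_0$ is finitely generated, $\mathrm{sn}(\Gamma_0)$ is a finite subgroup of $F^\times/F^{\times2}$. By Chebotarev's theorem we can choose two distinct odd primes $\mathfrak q_1,\mathfrak q_2$, unramified over $\mathbb Q$, at which $L$ is unimodular and every element of $\mathrm{sn}(\Gamma_0)$ is a square.

At an odd prime, a unimodular lattice of rank at least two represents every unit. Since $n+1\ge4$, we can successively choose mutually orthogonal vectors $x_i,y_i,z_i\in L_{\mathfrak q_i}$ of unit norm such that

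* $\langle y_i,y_i\rangle\langle z_i,z_i\rangle$ is a nonsquare for $i=1,2$;
* $\langle x_1,x_1\rangle$ is a square and $\langle x_2,x_2\rangle$ is a nonsquare.

Let $U_i\subset O(L_{\mathfrak q_i})$ be the kernel of reduction modulo $\mathfrak q_i$. It is a torsion free pro-$p$ group with $p$ odd, so the spinor norm is trivial on it. Put
$$K_{\mathfrak q_i}=\{1,\ r_{x_i},\ r_{y_i}r_{z_i},\ r_{x_i}r_{y_i}r_{z_i}\}\,U_i,\tag{33}$$
and $K_{\mathfrak p}=O(L_{\mathfrak p})$ at all other primes. Let $\Sigma$ consist of $\mathfrak q_1$, $\mathfrak q_2$, the primes above $2$, and the primes where $L$ is not unimodular.

**Proposition 6.** *For this $K$, the group $\Gamma$ is torsion free and $\Lambda$ contains a reflection.*

*Proof.* Let $\gamma\ne1$ in $\Gamma$ have finite order. Then $\gamma^2\in U_1$, so $\gamma$ is an involution. It lies in neither $U_1$ nor $U_2$, and its spinor norm is a square at both primes. By (33) this forces
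$$\gamma\equiv r_{x_1}\pmod{\mathfrak q_1},\qquad\gamma\equiv r_{x_2}r_{y_2}r_{z_2}\pmod{\mathfrak q_2}.$$
The multiplicity of $-1$ as an eigenvalue of an involution is unchanged by reduction modulo an odd prime. Here it would be both $1$ and $3$, which is impossible.

Each $K_{\mathfrak p}$ with $\mathfrak p\in\Sigma$ contains a reflection $r_{v_{\mathfrak p}}$. At $\mathfrak q_i$ take $v_{\mathfrak p}=x_i$. At the other primes take $v_{\mathfrak p}=v\in L_{\mathfrak p}$ with $\langle v,v\rangle$ of least valuation. Then $\langle v,v\rangle$ divides
$$2\langle x,v\rangle=\langle x+v,x+v\rangle-\langle x,x\rangle-\langle v,v\rangle$$
for all $x\in L_{\mathfrak p}$, so $r_v$ preserves $L_{\mathfrak p}$. By weak approximation there is $v\in E$ which is close to $v_{\mathfrak p}$ for each $\mathfrak p\in\Sigma$ and has positive norm at the noncompact place. Since $K_\Sigma$ is open, $r_v\in\Lambda$. ∎

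This proves the first part of Theorem 3. For the second, let $K$ be arbitrary, let $r\in G$ be any reflection, and put $D=D(r)$. Then $T_D$ is self-adjoint, and by Proposition 1 it commutes with the unramified Hecke operators. So some Hecke basis also diagonalizes $T_D$. For that basis the proof of (11) applies to $D$, with $c$ replaced by $1$ in (7) and (11). The resulting measure $\mu_D$ is nonzero and singular, so $\mu_D(\psi)\ne0$ for some $\psi\in A_0$. As in (23), we get $\sum_{t_j\le T}|\omega_j(\psi)|\gg T^{n-1}$. Cauchy's inequality and Weyl's law then give $S_\psi(T)\gg T^{n-2}$. ∎
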